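\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\PPull}{\mbox{\tt PUSH-PULL}}
\newcommand{\Push}{\mbox{\tt PUSH}}
\newcommand{\Pull}{\mbox{\tt PULL}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Near-Optimal Schedules for Rumor Spreading on Arbitrary Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that every informed vertex of an undirected $n$-vertex graph may push a rumor to one neighbor per round, and let $b$ be the number of rounds needed under the best choice of neighbors.
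We give a randomized quasi-polynomial-time algorithm that finds a schedule of $O(b\,(\log\log n)^7)+\polylog n$ rounds on every graph.
The best published guarantee, obtained in polynomial time by Elkin and Kortsarz~\cite{EK06}, is $O(b\log n/\log b)$.
Once $b$ exceeds a fixed power of $\log n$, our result lowers the worst-case factor from $\log n/\log\log n$ to a power of $\log\log n$.
The schedule comes from rounding a linear program, which therefore determines the optimal spreading time of each individual graph up to the same error.
\end{abstract}

\section{Introduction}

In \emph{rumor spreading}, one vertex of a graph holds a message that must reach all the others through calls between neighbors, made in synchronous rounds.
In the \Push{} protocol each informed vertex calls one neighbor per round and passes the rumor on.
In \Pull{} the uninformed vertices make the calls, and \PPull{} does both.
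With neighbors picked at random, these are the standard epidemic protocols for broadcasting~\cite{Demers87,Feige90}.

A central aim of the area is to read the spreading time off the graph.
Answering a question of Chierichetti, Lattanzi, and Panconesi~\cite{CLP10}, Giakkoupis~\cite{Gia14} proved that random \PPull{} takes $O(\log n\cdot\log(\Delta)/\alpha)$ rounds on graphs of vertex expansion $\alpha$ and maximum degree $\Delta$.
For conductance $\phi$ the corresponding bound is $O(\log(n)/\phi)$~\cite{Gia11}.
These bounds are optimal over all graphs of a given expansion, but they can be far off for a particular graph.
A complete binary tree has $\alpha,\phi=O(1/n)$, and a rumor covers it in $O(\log n)$ rounds.

The natural benchmark for a particular graph is the time achieved by the best choice of neighbors.
If a vertex may answer any number of pull requests, this is simply the largest distance from the source, and gossip protocols come close to it~\cite{CHKM12,Hae13}.
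If a vertex serves only one neighbor per round, as in \Push, the benchmark is the \emph{broadcast time} $b(G,s)$ of the graph $G$ from the source $s$.
This quantity is much less well understood.
Vertex expansion gives the one-sided estimate $b(G,s)=O(\log(n)/\alpha)$~\cite{GN16}.
Computing $b(G,s)$ is NP-hard~\cite{SCH81}, and approximating it has been studied since the work of Ravi~\cite{Ravi94} and of Kortsarz and Peleg~\cite{KP95}.
For twenty years the best published factor has been $O(\log n/\log b(G,s))$~\cite{EK06}.

\paragraph{Our Contribution.}

We show that, apart from an additive polylogarithmic term, a factor polynomial in $\log\log n$ can be achieved.

\begin{theorem}
\label{thm:main}
There is a randomized algorithm with running time $n^{O(\log^2 n)}$ that, given a connected undirected graph $G$ on $n$ vertices and a source $s$, finds with high probability a schedule that informs all vertices in
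\[
    O\big(b(G,s)\cdot(\log\log n)^7\big)+\polylog n
\]
rounds.
\end{theorem}

The bound of~\cite{EK06} gives a factor polynomial in $\log\log n$ only when $b(G,s)\geq\exp\big(\log n/(\log\log n)^{O(1)}\big)$.
Theorem~\ref{thm:main} gives such a factor as soon as $b(G,s)\geq\log^c n$, for an absolute constant $c$.
The theorem has two limitations.
The running time is not polynomial, and for graphs whose broadcast time is close to $\log n$ the additive term dominates, so there we do not improve on~\cite{EK06}.

The proof rounds a linear program that describes a fractional schedule with $L=O(\log^2 n)$ coarse time steps.
Plain sampling would multiply the number of calls by at least $\log n$, since every vertex must be reached.
It would also send too much of the fractional flow through some vertices.
We deal with the first difficulty by using edges backwards.
If many potential recipients all lead to the same vertex, we call one of them, let the rumor travel to that vertex, and send it back from there to the rest.
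We deal with the second by \emph{promising} that an overloaded vertex will be informed, and letting it take over the flow that passes through it.
Promises create new rounding problems.
The core of the proof arranges that each new problem is confined to one half of the current time interval.
The recursion then has depth $O(\log L)=O(\log\log n)$, and the costs of its levels add up instead of multiplying.

The proof has the following further consequences.
\begin{enumerate}
\item
The least time $\tau(G,s)$ for which our linear program is feasible satisfies
\[
    \tau(G,s)\leq b(G,s)\leq O\big(\tau(G,s)\cdot(\log\log n)^7\big)+\polylog n .
\]
So, unlike an expansion measure, $\tau$ bounds the optimal time from both sides on every graph.
\item
The guarantee of Theorem~\ref{thm:main} also holds for \emph{multicast}, where only given vertices need the rumor, and for \emph{gossip}, where every vertex starts with a rumor of its own (Appendix~\ref{sec:variants}).
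\end{enumerate}

\paragraph{Related Work.}

Ravi~\cite{Ravi94} approximated the broadcast time within $O(\log^2 n/\log\log n)$, and Bar-Noy, Guha, Naor, and Schieber~\cite{BGNS00} within $O(\log n)$.
Kortsarz and Peleg~\cite{KP95} found schedules of length $O(b(G,s)+\sqrt n)$.
Elkin and Kortsarz proved the bound quoted above~\cite{EK06}, and showed that a factor of $3-\epsilon$ is NP-hard to achieve~\cite{EK05}.
Recent papers list~\cite{EK06} as the best result for general graphs~\cite{BHKS25,BFV26}.
Constant factors are known for special classes, such as graphs of bounded pathwidth~\cite{AKSS25}.

Several of our ingredients come from earlier work.
Linear programs indexed by paths, with constraints conditioned on every prefix, were used for max-min allocation~\cite{BCG09,CCK09} and directed Steiner tree~\cite{Rot11}.
They are usually rounded from the root down, following Garg, Konjevod, and Ravi~\cite{GKR00}.
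Bamas and Rohwedder~\cite{BR23} used such a program to approximate max-min degree arborescences within a power of $\log\log n$ in quasi-polynomial time.
In that problem a constant fraction of the children of each vertex may be discarded, whereas we have to reach every vertex.
Letting recipients inform one another along short paths is the basis of~\cite{Ravi94,BGNS00,EK06}, and our grouping step resembles the clustering used for facility location~\cite{STA97}.
To shorten schedules we use heavy paths~\cite{ST83} and the halving scheme of line broadcasting~\cite{Far80}.
The new part is the procedure of Section~\ref{sec:long} that splits a time interval.

\section{Notation}

The graph $G=(V,E)$ is connected and undirected, $n=|V|$ is assumed large, and logarithms are binary.
A \emph{schedule} lets each informed vertex call at most one neighbor in each round.
Initially only $s$ is informed, and $b(G,s)$ is the least length of a schedule that informs all of $V$.
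``With high probability'' (w.h.p.) means with probability $1-n^{-\omega(1)}$.

In a rooted tree we designate one child of each inner vertex, having the most descendants, as \emph{heavy}.
The other children are \emph{light}.
A path from the root meets at most $\log n$ light children.

We fix the parameters
\begin{gather*}
    L=\lceil 3\log^2 n\rceil,\qquad h=\lceil 6\log L\rceil,\qquad \lambda=16h^2,\qquad M=12h\lambda^2,\\
    m=L^6,\qquad K=mM,\qquad \beta=L^{-5}.
\end{gather*}
Thus $h$, $\lambda$, $M$ are polynomial in $\log\log n$, while $L$, $m$, $K$, $1/\beta$ are polynomial in $\log n$.

We use Freedman's inequality~\cite{Fre75} in the following form.
Let $S_t$ be a martingale with $S_0=0$ and increments in $[-a,a]$, whose conditional variances always sum to at most $\sigma^2$.
Then $\Pr(\max_t|S_t|\geq y)\leq 2\exp(-y^2/(2\sigma^2+ay))$.

\section{Warm-up: Many Recipients from Few Calls}

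This section shows, in the simplest setting, what is gained by sending the rumor backwards.
We need one lemma, which is used again later.

\begin{lemma}
\label{lem:leaders}
Suppose that items are distributed among slots, at most $mM$ to a slot, and that we are given disjoint groups of $m$ items each.
Then we can efficiently choose a \emph{leader} from each group so that no slot contains more than $M$ leaders.
\end{lemma}

\begin{proof}
Let each group send $1/m$ units of flow through each of its items to the slot of that item.
Every group sends one unit, and every slot receives at most $M$.
By integrality of maximum flow there is an integral flow with the same properties.
\end{proof}

\begin{proposition}
\label{prop:warmup}
Let $A,B,Z\subseteq V$ be disjoint, with $A$ informed.
Suppose each vertex of $B$ is assigned to a neighbor in $A$, at most $mM$ to the same one, and each vertex of $Z$ has at least $m$ neighbors in $B$.
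Then $M+m$ rounds suffice to give every vertex of $Z$ an informed neighbor.
\end{proposition}

\begin{proof}
Go through $Z$ once.
Whenever the current vertex has $m$ neighbors in $B$ that belong to no group yet, make them a group with this vertex as its center.
Afterwards every vertex of $Z$ has a neighbor in some group.
By Lemma~\ref{lem:leaders}, $A$ can inform one member of each group in $M$ rounds.
That member calls the center, and the center calls the other $m-1$ members.
\end{proof}

Calling all of $B$ directly could take $mM$ rounds, and the usual analysis of a random sample needs about $M\log|Z|$.
The detour through the centers replaces these products by a sum.
In the main proof, $M$ goes into the approximation factor and $m$ into the additive term.

\section{Rounding a Fractional Schedule}

This section proves Theorem~\ref{thm:main}.
In outline, we keep a set of pairs (vertex, time) at which we have promised to deliver the rumor.
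Time is divided into blocks.
Each promise is either backed by actual calls, or supported by fractional flow inside its block.
Initially there is one block, and at the end every block is a single time step, so that all promises are backed by calls.

To split a block we must round the flow that crosses its middle, without losing the support of any promise in the second half.
Sampling does this safely if no vertex in the first half carries more than $1/\polylog n$ units of flow.
We reach that situation in $h$ stages, each of which halves the largest amount carried.
A stage uses the idea of Proposition~\ref{prop:warmup} for contributions that are too large to be sampled.
The promises it makes in the first half are supported by flow that stays in the first half, and are left to the recursion.

Sections~\ref{sec:plans} and~\ref{sec:ops} define fractional schedules and the operations we apply to them.
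Section~\ref{sec:promises} states what the algorithm maintains.
Long and short blocks are treated in Sections~\ref{sec:long} and~\ref{sec:short}, and Section~\ref{sec:proof} extracts the schedule.

\subsection{Plans}
\label{sec:plans}

Fix an integer $T$ with $1\leq T\leq n$, and let $\rho=\lceil T/\log^2 n\rceil$.
A \emph{node} is a pair $(v,i)$ of a vertex and an integer, its \emph{layer}.
One layer stands for about $\rho$ rounds.
A \emph{route} is a simple path in $G$ with at most $\rho$ edges, possibly a single vertex.
Its \emph{body} is the route without its first vertex, except that a one-vertex route is its own body.

\begin{definition}
A \emph{plan} is a finite rooted tree of \emph{states}, each of which sits at a node.
A non-root state $p$ whose parent sits at $(v,i)$ has a \emph{slot} in $\{1,\dots,\rho+2\}$, a probability $q(p)\in(0,1]$, and a route from $v$ to some vertex $u$.
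It sits at $(u,i+1)$, and it \emph{visits} the nodes $(y,i+1)$ with $y$ in the body of its route.

For a descendant $p'$ of $p$, let $q(p,p')$ be the product of the probabilities of the states after $p$ on the path to $p'$.
We count $p$ as its own descendant, with $q(p,p)=1$.
For non-root $p$, let $r(p,z)$ be the sum of $q(p,p')$ over the descendants $p'$ that visit node $z$.
We require:
\begin{enumerate}
\item[(P1)] the children of a state that have the same slot have total probability at most $1$;
\item[(P2)] $r(p,z)\leq 1$ for every non-root state $p$ and every node $z$.
\end{enumerate}
\end{definition}

A \emph{system} is a finite list of plans with positive weights.
The weight of a state $p$ is the weight of its plan times $q(\text{root},p)$.
The \emph{inflow} of a node is the total weight of the non-root states that visit it.
Its \emph{load} is the total weight of the states that sit at it and have children, roots included.
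We call a node a root if some plan is rooted there.
At a node that is not a root, the inflow is at least the load.

\begin{lemma}
\label{lem:lp}
There is a linear program of size $n^{O(L)}$, depending on $G,s,T$, that is feasible whenever $T\geq b(G,s)$.
From any feasible solution we can compute, in time $n^{O(L)}$, a plan rooted at $(s,0)$ and contained in layers $0,\dots,L$.
With weight $1$, this plan has all loads and inflows at most $1$, and inflow exactly $1$ at every node $(v,L)$.
\end{lemma}

The proof is in Appendix~\ref{sec:lp}.
We let $\tau(G,s)$ be the least feasible $T$, and take $T=\tau(G,s)$ from now on.

\subsection{Cuts and Lotteries}
\label{sec:ops}

To \emph{cut} a system at node $z$, take each non-root state $p$ that sits at $z$ and has children.
Move its children, with their subtrees, to a new plan rooted at $z$ whose weight is that of $p$.
A cut changes no load and no inflow.

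A \emph{branch} is a non-root state, its \emph{top}, together with its subtree.
Its weight is that of its top, and we identify it with its top.
A branch $p$ of weight $w$ \emph{contributes} $w\cdot r(p,z)$ to the inflow of $z$.
To \emph{release} a branch is to make its top the root of a plan of the same weight.
Branches that have been detached from their parents but not yet released still count as part of the system, and cuts apply to them.

A \emph{lottery of weight $\omega$} is a set of branches of total weight at most $\omega$.
To \emph{draw} it, select at most one branch, each with probability equal to its weight divided by $\omega$.
Then rescale the selected branch to weight $\omega$ and delete the others.
A set of branches of total weight at most $N\omega$ can be \emph{divided} into $N$ lotteries of weight $\omega$, by taking $N$ copies scaled by $1/N$.
By (P1), this applies to the children in one slot of all plans rooted at a node of load at most $N\omega$.
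In that case we say that we divide the slot.
Roots left without children are discarded.
All these operations preserve (P1) and (P2).

A \emph{batch} is a sequence of draws from lotteries of a common weight $\omega$, all formed before the first draw.
Between draws we may cut, and we may release drawn branches.

\begin{lemma}
\label{lem:batch}
Fix a batch and a node $z$ whose inflow at the start of the batch is at most $A$.
Suppose that some branches of the batch are designated in advance, and that each of them contributes at most $a$ to the inflow of $z$ if it is drawn.
Let $S_t$ be the total change that the first $t$ draws make to the contribution of designated branches.
With probability at least $1-2e^{-L}$, we have $|S_t|\leq A/L^2+L^3a$ for all $t$.
\end{lemma}

\begin{proof}
The expected contribution of a lottery after its draw equals its contribution just before.
So $S_t$ is a martingale with increments in $[-a,a]$.
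The conditional variance of an increment is at most $a$ times the contribution of the lottery just before the draw.
Cuts only remove states from a waiting lottery, so these variances sum to at most $aA$.
For $y=A/L^2+L^3a$ we have $y^2\geq4LaA$ and $y^2\geq2Lay$.
Hence $y^2/(2aA+ay)\geq L$, and Freedman's inequality applies.
\end{proof}

We apply this lemma only polynomially many times, so we assume from now on that its conclusion always holds.
Designating all branches, we may take $a=\omega$ by (P2).
Thus during a batch the inflow of $z$ stays at most
\begin{equation}
\label{eq:growth}
    (1+L^{-2})A+L^3\omega ,
\end{equation}
even if we continue to count the tops released in the batch.
The same expression bounds the total contribution of the drawn branches.

\subsection{Promises}
\label{sec:promises}

The algorithm maintains the following objects.
\begin{itemize}
\item A range of layers starting at $0$, partitioned into \emph{blocks} of consecutive layers, and for each block a system contained in it.
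\item A set of \emph{marked} nodes, which includes all roots. These are the promises.
\item A list of \emph{direct calls}, each from a marked node $(v,i)$ to a neighbor of $v$.
\item A subgraph $H$ of $G$, initially empty, whose degrees will remain polylogarithmic.
\end{itemize}

\begin{definition}
\label{def:served}
Node $(u,i')$ is \emph{served} if there are a marked node $(v,i)$ with $i<i'$ and a vertex $v'$ such that
\begin{enumerate}
\item $v'=v$, or $(v,i)$ has a direct call to $v'$; and
\item $\dist_H(v',u)\leq2\lambda\rho\,(i'-i)$.
\end{enumerate}
A marked node other than $(s,0)$ that is not served is \emph{pending}.
A block has \emph{type} $(x,\Gamma,\epsilon)$ if all its loads are at most $x$, all its inflows are at most $\Gamma$, and all its pending nodes have inflow at least $1-\epsilon$.
\end{definition}

We sometimes insert new layers, and then all later layers are renumbered along with everything attached to them.
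This keeps served nodes served, as does adding marks, direct calls, or edges of $H$.

At the start there is one block, with layers $0,\dots,L$ and the plan of Lemma~\ref{lem:lp}.
We mark $(s,0)$ and all nodes $(v,L)$.
This block has type $(2,1,0)$.

\subsection{The Case of a Long Block}
\label{sec:long}

The next lemma is the main step of the proof.

\begin{lemma}
\label{lem:long}
Consider a block with $\ell$ layers and type $(x,\Gamma,\epsilon)$, where $\lambda<\ell\leq L+1$, $2\leq x\leq\lambda$, and $1\leq\Gamma\leq L^{O(1)}$.
W.h.p.\ we can replace it by two blocks of type
\[
    \big(x+12h,\ \ 4\Gamma+L^6,\ \ \epsilon+2\lambda^2/M+8/L\big).
\]
Each of them has at most $3\ell/4$ layers, and together they have at most $(1+\frac1{4h})\ell$.
Each of their nodes gets at most $3hM(\rho+2)$ new direct calls, and the degrees of $H$ grow by at most $L^{O(1)}$.
\end{lemma}

\subsubsection{The Procedure}

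Call the first $\lfloor\ell/2\rfloor$ layers of the block \emph{early} and the rest \emph{late}.
Let $W=\lceil\ell/\lambda\rceil$ and $\delta=2W$.
Partition the early layers into at most $\lambda$ \emph{windows} of at most $W$ consecutive layers.

Insert $h\delta$ new layers after the early ones.
Together with the early layers they form the first new block, and the late layers form the second.
Since $h\delta\leq4h\ell/\lambda=\ell/(4h)$, the sizes of the new blocks are as claimed.

We work on a system $X$, initially that of the old block, and describe it in the old numbering of the layers.
For an early node $z=(v,i)$ and $0\leq j\leq h$, write $z[j]$ for the node $(v,i+j\delta)$ of the first new block.
For a late node $z$, let $z[j]$ be its new position, for every $j$.
When the procedure ends, $X$ will lie in the late layers and be the system of the second block.

The system $Y$ of the first block is built from copies.
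To \emph{store} a plan with delay $j$ and factor $c$, we take a copy, delete its late states, shift it by $j\delta$ layers, multiply its weight by $c$, and add it to $Y$.
We begin by storing all plans of $X$ with delay $0$ and factor $1$.

One rule is in force throughout.

\medskip\noindent\emph{Late rule.}
At the start and after every draw, cut $X$ at each late node of load at least $1$, and mark that node.

\medskip
We run stages $j=0,\dots,h-1$, followed by a final sweep, for which $j=h$.
In stage $j$ and in the sweep we write $\mu=\lambda2^{-j}$.
We will show that each of them starts in the following situation:
\begin{equation}
\label{eq:inv}
    \text{early nodes have load at most $\mu$ in $X$, and $z[j]$ is marked for every root $z$ of $X$.}
\end{equation}
Each stage, and the sweep, begins by \emph{pruning} $X$, that is, by deleting the early states that have no late descendant.
Stage $j$ then takes four steps.

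\medskip\noindent\emph{Step 1: Make promises.}
Call an early node \emph{busy} if it is a root or has inflow at least $\mu/8$.
Store all plans of $X$ with delay $j$ and factor $8/\mu$.
Mark $z[j]$ for every busy $z$, and cut $X$ at all busy nodes.

Next consider each state, say in layer $i$, whose route has an inner vertex $y$ with $(y,i)$ busy.
Take the last such $y$ and remove the part of the route before $y$.
Detach the branch from its parent, and put it in the \emph{relay list} of $(y,i)$.
From now on, a state that visits a busy node sits at that node and has no children.

\medskip\noindent\emph{Step 2: Draw candidates.}
Divide each slot of each busy node into $K$ lotteries of weight $\mu/K$.
Divide each relay list into as few lotteries of that weight as possible.
Draw all these lotteries as one batch.

For each branch drawn from a relay list, add its whole route to $H$, release it, and mark $z[j+1]$, where $z$ is the node of its top.
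The other drawn branches are \emph{candidates}, and we add the bodies of their routes to $H$.
Each candidate comes from a slot of a busy node, its \emph{origin} $o$.
To \emph{call} the candidate is to give $o[j]$ a direct call to the first vertex of the body.
No direct call is needed if the route is a single vertex.

\medskip\noindent\emph{Step 3: Form groups.}
A candidate $p$ is \emph{strong} for a late node $z$ if $r(p,z)\geq\beta$.
As long as there are $m$ ungrouped candidates that are strong for the same late node and have their origins in the same window, make them a group with that node as its \emph{center}.
Choose leaders by Lemma~\ref{lem:leaders}, at most $M$ from each slot of each busy node, and call them.

For each grouped candidate $p$, with center $z$, independently pick a descendant $p'$ that visits $z$, with probability $q(p,p')/r(p,z)$.
Add to $H$ the routes of the states after $p$ on the path to $p'$.
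Then release $p$, and mark $z'[j+1]$, where $z'$ is the node of its top.

\medskip\noindent\emph{Step 4: Sample the rest.}
Partition the ungrouped candidates of each slot into at most $M$ sets of at most $m$.
These sets are lotteries of weight $\mu/M$, and we draw them as one batch.
After each draw, call the drawn candidate, release it, and mark $z[j]$ for the node $z$ of its top.
Store the released plan with delay $j$ and factor $8/\mu$.

The \emph{added load} of an early node is the sum of its loads in the plans released so far in this step, each taken at the moment of release.
As soon as the added load of a node $z$ reaches $\mu/8$, cut $X$ at $z$ and mark $z[j]$.
At the end of the stage, mark $z[j+1]$ for every root $z$ of $X$.

\medskip\noindent\emph{The sweep.}
Now $\mu=\lambda2^{-h}\leq\beta$.
Go through the early layers in order.
In each layer, divide every slot of every root into three lotteries of weight $\mu$, and draw these as one batch.
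After each draw, add the body of the drawn branch to $H$, call the branch, release it, and mark $z[h]$ for the node $z$ of its top.
Store the released plan with delay $h$ and factor $1/\mu$.

Added load is defined as in Step~4, but is accumulated over the entire sweep.
As soon as the added load of an early node $z$ reaches $\mu$, cut $X$ at $z$ and mark $z[h]$.

\medskip
After the sweep no plan of $X$ is rooted in an early layer.
The procedure has at most $2h+\lfloor\ell/2\rfloor\leq L$ batches.
All lottery weights lie between $L^{-O(1)}$ and $1$.

\subsubsection{Loads and Calls}

\begin{claim}
\label{clm:loads}
Condition~\eqref{eq:inv} holds for $j=0,\dots,h$, and in the sweep no early load exceeds $3\mu$.
Both new blocks have loads at most $x+12h$.
\end{claim}

\begin{proof}
For $j=0$, condition~\eqref{eq:inv} holds because $x\leq\lambda$.
The statement about roots is restored at the end of each stage.
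Assume~\eqref{eq:inv} for stage $j$.
Busy nodes have load $0$ at the end of the stage, as all their slots have been drawn.

An early node that is not busy is not a root at Step~1, and has inflow less than $\mu/8$.
By~\eqref{eq:growth} with $\omega=\mu/K$, its load after Step~2 is at most $\mu/4$.
Step~3 does not increase this load, and Step~4 increases it by at most the added load.
By (P2), one draw raises the added load by at most $\mu/M$.
Once the node is cut, the added load stops growing.
So the added load is at most $\mu/8+\mu/M\leq\mu/4$, and the final load is at most $\mu/2$.
This proves~\eqref{eq:inv} for $j+1$.

In the sweep, the same argument bounds the added load by $2\mu$, and hence the load by $3\mu$.
Three lotteries per slot therefore suffice.

The initial copy in $Y$ has loads at most $x$.
After scaling, each stage adds at most $8$ to any load of $Y$ in Step~1 and at most $2$ in Step~4.
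The sweep adds at most $2$.
The total is at most $x+10h+2$.

A late node of load less than $1$ gains at most $1$ in a draw.
Once the late rule cuts it, its load never changes again.
So late loads are at most $\max\{x,2\}=x$.
\end{proof}

The roots of all stored plans are marked, by~\eqref{eq:inv} and by the marks placed at release.
A node of the first block equals $o[j]$ for at most one $o$ for each $j$.
It therefore gets at most $(2hM+3)(\rho+2)$ new direct calls, and the second block gets none.

\subsubsection{Support for the Promises}

We first check that a released branch has really been reached.

\begin{claim}
\label{clm:served}
Let $z$ be visited by the top of a released branch.
If the release happened in Step~2 or~3 of stage $j$, then $z[j+1]$ is served.
If it happened in Step~4 of stage $j$, or in the sweep with $j=h$, then $z[j]$ is served.
\end{claim}

\begin{proof}
In Step~4 and in the sweep, the branch was called from a marked node in a layer before that of $z[j]$, and its body lies in $H$.

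A branch released in Step~2 comes from the relay list of a busy node $z'$ in the same early layer as $z$.
The node $z'[j]$ is marked, it lies $\delta$ layers before $z[j+1]$, and $H$ contains the route from its vertex.

For Step~3, let $p$ be a member of a group with leader $p^*$.
Let their origins be in layers $i$ and $i^*$, so that $i^*\leq i+W-1$.
For each member, its body and the routes added in Step~3 form a connected subgraph of $H$.
This subgraph has at most $\ell\rho$ edges and contains the vertex of the center.
So every vertex of the body of $p$ is within distance $2\ell\rho\leq2\lambda\rho W$ in $H$ of the first vertex of the body of $p^*$.
The leader is called from layer $i^*+j\delta$, and $z[j+1]$ lies in layer $i+1+(j+1)\delta$ or later.
The difference is at least $W$, as Definition~\ref{def:served} requires.
\end{proof}

\begin{claim}
\label{clm:early}
Every pending node of the first new block has inflow at least $1-\epsilon$ in $Y$.
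\end{claim}

\begin{proof}
Nodes that were pending before the split keep their inflow in the initial copy.
Nodes marked at a release are served, by Claim~\ref{clm:served}.
A node $z[j+1]$ marked at the end of a stage is served if $z[j]$ is marked, by taking $v'=v$ in Definition~\ref{def:served}.
Otherwise it was already marked at a release.

If a busy node $z$ is not a root, its inflow is at least $\mu/8$, and the copy stored in Step~1 gives $z[j]$ inflow at least $1$.
If it is a root, then $z[j]$ was marked before.

Finally, suppose $z[j]$ is marked because of its added load.
If one of the plans counted in the added load is rooted at $z$, then $z[j]$ is served.
Otherwise these plans give $z$ an inflow at least as large as its added load.
Their stored copies then give $z[j]$ inflow at least $1$.
\end{proof}

The purpose of the groups is to protect the late promises.

\begin{claim}
\label{clm:late}
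Every pending node of the second new block has inflow at least $1-\epsilon-2\lambda^2/M-8/L$.
\end{claim}

\begin{proof}
For a late node $z$, let $I$ be its inflow in $X$ plus the weights of all tops that visited $z$ and have been released during the procedure.
Pruning, cutting, forming relay lists, and releasing leave $I$ unchanged.
So $I$ changes only in draws.

Consider a batch, and let $A$ be the value of $I$ at its start.
In Step~2 and in the sweep, designate all branches.
In Step~4, designate the candidates that were not strong for $z$ in Step~3, and note that later cuts can only decrease $r(p,z)$.
In every case a designated branch contributes at most $\beta$ if drawn.
Lemma~\ref{lem:batch} gives $|S_t|\leq(A+1)/L^2$ for all $t$.

In Step~4 the contribution of the other candidates may be lost completely.
But Step~3 leaves fewer than $m$ ungrouped candidates that are strong for $z$ in each of the at most $\lambda$ windows.
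Each has weight $\mu/K$, so together they contribute at most $\theta=\lambda\mu/M<1$.
For the other batches put $\theta=0$.

If $A\geq3$, then $I\geq1$ throughout the batch.
If $A<3$, then $I$ falls by at most $8/L^2+\theta$ between any two moments of the batch.
There are at most $L$ batches, and the values of $\mu$ sum to at most $2\lambda$.
Hence $\min\{1,I\}$ falls by at most $8/L+2\lambda^2/M$ between any two moments of the procedure.

Now suppose that $z$ is pending at the end.
By Claim~\ref{clm:served} no released top visited it, so $I$ equals its inflow.
Either $z$ was pending at the start, with $I\geq1-\epsilon$, or it was first marked by the late rule.
In the second case it had load at least $1$ and was not a root, so $I\geq1$ at that moment.
\end{proof}

\subsubsection{Finishing the Proof of Lemma~\ref{lem:long}}

It remains to bound the inflows from above, and to bound the degrees of $H$.
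Applying~\eqref{eq:growth} to at most $L$ batches shows that every inflow in $X$ stays at most $\Gamma^*=2\Gamma+2L^4$, even counting the tops released in the current batch.
This proves the inflow bound for the second block.
For $Y$ we need more, because stored plans are scaled up.

\begin{claim}
\label{clm:inflow}
All inflows in $Y$ are at most $4\Gamma+L^6$.
\end{claim}

\begin{proof}
At the end of a stage, the only states that visit a busy node are childless, and the next pruning removes them.
Any other early node has inflow at most $\mu/4$ after Step~2.
By~\eqref{eq:growth} it has inflow at most $L^4\mu/2$ after Step~4.
So in every stage $j\geq1$ and in the sweep, all early inflows are at most $L^4\mu$ after pruning, for the current value of $\mu$.
By~\eqref{eq:growth} they remain $O(L^4\mu)$ during that stage or the sweep.

Therefore each stage $j\geq1$, and each batch of the sweep, adds $O(L^4)$ to any inflow of $Y$.
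These add up to $O(L^5)$.
The initial copy contributes at most $\Gamma$.
Stage $0$ stores with factor $8/\lambda\leq1$, so it contributes at most $\Gamma+\Gamma^*$.
\end{proof}

We now count the paths added to $H$ that contain a given vertex $y$.
Each adds at most $2$ to the degree of $y$.
Fix a layer $i$ and a batch of weight $\omega$.
At most $\Gamma^*/\omega$ drawn branches have a top that visits $(y,i)$.
The relay list of $(y,i)$ yields at most $\Gamma^*/\omega+1$ lotteries.
This accounts for the paths added in Step~2 and in the sweep.

Every vertex of a route added in Step~3 is visited by a state on one of the chosen paths from $p$ to $p'$.
A descendant $p''$ of $p$ lies on this path with probability
\[
    \frac{q(p,p'')\,r(p'',z)}{r(p,z)}\leq\frac{q(p,p'')}{\beta},
\]
by (P2).
So the expected number of chosen paths with a state that visits $(y,i)$ is at most
\[
    \sum_p \frac{r(p,(y,i))}{\beta}\leq\frac{\Gamma^*K}{\mu\beta}=L^{O(1)} .
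\]
The choices are independent, so by a Chernoff bound the actual number is $L^{O(1)}$ w.h.p.
Summing over layers and batches bounds the increase in the degree of $y$ by $L^{O(1)}$.
Together with Claims~\ref{clm:loads} and~\ref{clm:early}--\ref{clm:inflow}, this proves Lemma~\ref{lem:long}.
\qed

\subsection{The Case of a Short Block}
\label{sec:short}

In a short block we cannot afford to insert layers, so we remove one layer at a time.

\begin{lemma}
\label{lem:short}
Consider a block with $2\leq\ell\leq\lambda$ layers and type $(x,\Gamma,\epsilon)$, where $2\leq x\leq\lambda$, $1\leq\Gamma\leq L^{O(1)}$, and $\epsilon<1$.
W.h.p.\ we can split it into its first layer, which has no pending nodes, and a block of type
\[
    \big(x,\ \ (1+L^{-2})^2\,\Gamma+3L^3,\ \ \epsilon+\lambda/M+16/L^2\big).
\]
Only nodes of the first layer get new direct calls, at most $2M(\rho+2)$ each.
The degrees of $H$ grow by at most $L^{O(1)}$.
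\end{lemma}

\begin{proof}
No state visits the first layer of a block, so that layer has no pending nodes.
Let it be the only early layer and the only window, and put $\delta=0$.
Run stage $0$ with the late rule in force, and store nothing.
The busy nodes are the roots in the first layer, the relay lists are empty, and after the stage $X$ lies in the late layers.

Claim~\ref{clm:served} still holds, since now $2\ell\rho\leq2\lambda\rho$, and a difference of one layer suffices in Step~3.
The proof of Claim~\ref{clm:late} applies with two batches, and with $\theta=\lambda/M$ because there is one window.
The inflow bound follows from~\eqref{eq:growth}.
The bounds on late loads and on $H$ are proved as before.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Apply Lemma~\ref{lem:long} to all blocks with more than $\lambda$ layers, and repeat.
Since $(3/4)^h(L+1)\leq1$, this ends after at most $h$ levels.
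The number of layers is then at most $(1+\frac1{4h})^h(L+1)\leq2L$.
Next apply Lemma~\ref{lem:short} until all blocks are single layers.

Each block arises from at most $h$ applications of the first lemma and at most $\lambda$ of the second.
So its type $(x,\Gamma,\epsilon)$ satisfies
\[
    x\leq2+12h^2\leq\lambda,\qquad
    \Gamma\leq4^hL^{O(1)}=L^{O(1)},\qquad
    \epsilon\leq\frac{(2h+1)\lambda^2}{M}+\frac{8h}{L}+\frac{16\lambda}{L^2}\leq\frac12 .
\]
In particular the hypotheses of the lemmas hold throughout.
In a block of one layer all inflows are zero.
Hence at the end no node is pending.
Every vertex occurs in a marked node, the maximum degree $\Lambda$ of $H$ is $L^{O(1)}$, and no node has more than
\[
    C=4h^2M(\rho+2)=O(h^7\rho)
\]
direct calls.
Note that $C\geq2\lambda\rho$.

We turn these objects into a schedule.
Form a weighted directed graph on $V$ that contains every edge of $H$ in both directions, with length $1$.
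For each vertex $v$, list the direct calls of all nodes $(v,i)$ in order of layer, and let the $k$-th be an arc of length $k$.
Let $i_v$ be the first layer in which $v$ is marked.

\begin{claim}
\label{clm:dist}
In this graph, every vertex $u$ is at distance at most $2C\,i_u$ from $s$.
\end{claim}

\begin{proof}
We use induction on $i_u$, and the case $u=s$ is trivial.
Otherwise $(u,i_u)$ is served by a marked node $(v,i)$ with $i_v\leq i<i_u$.
A direct call of $(v,i)$ has length at most $C(i-i_v+1)\leq C(i_u-i_v)$.
The path in $H$ has length at most $2\lambda\rho(i_u-i)\leq C(i_u-i_v)$.
Adding these to the bound $2C\,i_v$ for $v$ gives the claim.
\end{proof}

Take a shortest-path tree from $s$.
Let each vertex, once informed, call its heavy child first, then its other children along edges of $H$, and then the remaining ones in order of arc length.
A heavy child waits one round.
A light child waits at most $1+\Lambda$ rounds more than the length of its arc.
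So all vertices are informed within
\[
    4CL+(\Lambda+1)\log n=O\big(h^7(T+\log^2 n)\big)+L^{O(1)}
\]
rounds.
Since $h=O(\log\log n)$ and $T=\tau(G,s)\leq b(G,s)$, this proves the bound of the theorem, and also the two-sided estimate in terms of $\tau$.

Finally, the initial plan has $n^{O(L)}$ states.
One batch, with the accompanying cuts and copies, multiplies the number of states by at most $L^{O(1)}$.
Each block arises from $O(hL)$ batches, and $L^{O(hL)}\leq n^{O(L)}$.
The running time is therefore $n^{O(L)}=n^{O(\log^2 n)}$.
\qed

\begin{thebibliography}{99}
\small
\bibitem{AKSS25} A.~Aminian, S.~Kamali, S.-M. Seyed-Javadi, and Sumedha. On the complexity of telephone broadcasting: From cacti to bounded pathwidth graphs. arXiv:2501.12316, 2025.
\bibitem{BR23} \'E.~Bamas and L.~Rohwedder. Better trees for Santa Claus. In \emph{STOC}, 2023.
\bibitem{BGNS00} A.~Bar-Noy, S.~Guha, J.~Naor, and B.~Schieber. Message multicasting in heterogeneous networks. \emph{SIAM J. Comput.}, 30(2), 2000.
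\bibitem{BCG09} M.~Bateni, M.~Charikar, and V.~Guruswami. MaxMin allocation via degree lower-bounded arborescences. In \emph{STOC}, 2009.
\bibitem{BFV26} \'E.~Bonnet, C.~Feghali, and M.~Vasilakis. Faster parameterized broadcasting. arXiv:2607.01770, 2026.
\bibitem{BHKS25} J.~Bringolf, H.~A. Harutyunyan, S.~Kamali, and S.-M. Seyed-Javadi. On hardness and approximation of broadcasting in structured graphs. arXiv:2510.20026, 2025.
\bibitem{CHKM12} K.~Censor-Hillel, B.~Haeupler, J.~Kelner, and P.~Maymounkov. Global computation in a poorly connected world: Fast rumor spreading with no dependence on conductance. In \emph{STOC}, 2012.
\bibitem{CCK09} D.~Chakrabarty, J.~Chuzhoy, and S.~Khanna. On allocating goods to maximize fairness. In \emph{FOCS}, 2009.
\bibitem{CLP10} F.~Chierichetti, S.~Lattanzi, and A.~Panconesi. Rumour spreading and graph conductance. In \emph{SODA}, 2010.
\bibitem{Demers87} A.~Demers et al. Epidemic algorithms for replicated database maintenance. In \emph{PODC}, 1987.
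\bibitem{EK05} M.~Elkin and G.~Kortsarz. A combinatorial logarithmic approximation algorithm for the directed telephone broadcast problem. \emph{SIAM J. Comput.}, 35(3), 2005.
\bibitem{EK06} M.~Elkin and G.~Kortsarz. Sublogarithmic approximation for telephone multicast. \emph{J. Comput. Syst. Sci.}, 72(4), 2006.
\bibitem{Far80} A.~M. Farley. Minimum-time line broadcast networks. \emph{Networks}, 10(1), 1980.
\bibitem{Feige90} U.~Feige, D.~Peleg, P.~Raghavan, and E.~Upfal. Randomized broadcast in networks. \emph{Random Struct. Algorithms}, 1(4), 1990.
\bibitem{Fre75} D.~A. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.}, 3(1), 1975.
\bibitem{GKR00} N.~Garg, G.~Konjevod, and R.~Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. \emph{J. Algorithms}, 37(1), 2000.
\bibitem{GN16} M.~Ghaffari and C.~Newport. How to discreetly spread a rumor in a crowd. In \emph{DISC}, 2016.
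\bibitem{Gia11} G.~Giakkoupis. Tight bounds for rumor spreading in graphs of a given conductance. In \emph{STACS}, 2011.
\bibitem{Gia14} G.~Giakkoupis. Tight bounds for rumor spreading with vertex expansion. In \emph{SODA}, 2014. arXiv:1302.6243.
\bibitem{Hae13} B.~Haeupler. Simple, fast and deterministic gossip and rumor spreading. In \emph{SODA}, 2013.
\bibitem{KP95} G.~Kortsarz and D.~Peleg. Approximation algorithms for minimum-time broadcast. \emph{SIAM J. Discrete Math.}, 8(3), 1995.
\bibitem{Ravi94} R.~Ravi. Rapid rumor ramification: Approximating the minimum broadcast time. In \emph{FOCS}, 1994.
\bibitem{Rot11} T.~Rothvo\ss. Directed Steiner tree and the Lasserre hierarchy. arXiv:1111.5473, 2011.
\bibitem{STA97} D.~B. Shmoys, \'E.~Tardos, and K.~Aardal. Approximation algorithms for facility location problems. In \emph{STOC}, 1997.
\bibitem{SCH81} P.~J. Slater, E.~J. Cockayne, and S.~T. Hedetniemi. Information dissemination in trees. \emph{SIAM J. Comput.}, 10(4), 1981.
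\bibitem{ST83} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 26(3), 1983.
\end{thebibliography}

\appendix

\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:lp}}
\label{sec:lp}

\paragraph{The program.}
There is a variable $x_\pi\geq0$ for each sequence $\pi=(\sigma_1,v_1,\dots,\sigma_i,v_i)$ of slots and vertices, of length $|\pi|=i\leq L$.
Put $v_0=s$.

If $i\geq1$ and $v_i\neq v_{i-1}$, further variables describe a flow of value $x_\pi$ from $v_{i-1}$ to $v_i$ along walks of at most $\rho$ edges.
This is an ordinary flow in the acyclic network made of $\rho+1$ copies of $V$.
Let $x_{\pi,y}$ be the total flow on the arcs that enter copies of $y$.
If $v_i=v_{i-1}$, let $x_{\pi,y}=x_\pi$ for $y=v_i$, and $x_{\pi,y}=0$ otherwise.
The remaining constraints are $x_\emptyset=1$ and
\begin{align}
    \sum_{u\in V}x_{\pi\sigma u}&\leq x_\pi
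    &&\text{for all $\pi$ with $|\pi|<L$ and all slots $\sigma$,}\label{eq:lp1}\\
    \sum_{\pi'\text{ extends }\pi,\ |\pi'|=j}x_{\pi',y}&\leq x_\pi
    &&\text{for all $\pi$, all $y\in V$, and $|\pi|<j\leq L$,}\label{eq:lp2}\\
    \sum_{|\pi|=L,\ v_L=v}x_\pi&\geq1
    &&\text{for all $v\in V$.}\label{eq:lp3}
\end{align}
The program has size $n^{O(L)}$.

\paragraph{From a solution to a plan.}
Decompose each flow into polynomially many walks, and shorten each walk to a simple path.
The root of the plan corresponds to the empty sequence.
A state corresponding to $\pi$ has one child for each extension $\pi\sigma u$ and each path in the flow of that extension.
The probability of this child is the flow on the path divided by $x_\pi$.
If $u$ is the last vertex of $\pi$, the only path is the one-vertex route, and its flow is $x_{\pi\sigma u}$.

Condition (P1) follows from~\eqref{eq:lp1}.
Condition (P2) is trivial for a node in the layer of $p$, and follows from~\eqref{eq:lp2} for later layers.
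Constraint~\eqref{eq:lp2} for the empty sequence bounds all inflows, and hence all loads, by $1$.
Constraint~\eqref{eq:lp3} gives inflow $1$ at each $(v,L)$.

\paragraph{Feasibility.}
Let $T\geq b(G,s)$, and take the tree of an optimal schedule, in which the parent of a vertex is the vertex that informs it.
The edges to heavy children partition $V$ into \emph{heavy paths}.
Cut each heavy path, from the top, into segments of $\rho$ vertices, the last of which may be shorter.

We \emph{activate} vertices layer by layer, starting with $s$ in layer $0$.
In each step an active vertex uses its slots as follows.
\begin{itemize}
\item
One slot keeps it active, through the one-vertex route.
\item
One slot serves its heavy path.
In the step after it becomes active, the first vertex of a segment activates the first vertex of the next segment, if there is one.
From the following step on it is responsible for its own segment.
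A vertex responsible for $k\geq2$ consecutive vertices, starting with itself, activates the first of the last $\lfloor k/2\rfloor$ of them and hands those over.
All these routes follow the heavy path.
\item
The other $\rho$ slots activate its light children, $\rho$ per step, in the order of the optimal schedule.
\end{itemize}
In any one step, the routes with at least one edge have disjoint bodies, and these consist of inactive vertices.
So no node is visited twice, and the corresponding $0/1$ solution satisfies~\eqref{eq:lp1} and~\eqref{eq:lp2}.

Consider a part of a root path that starts at the top of a heavy path, follows $k$ of its edges, and then goes to the $k'$-th light child.
The optimal schedule spends at least $k+k'$ rounds on it.
The activation process spends at most $(k+k')/\rho+\lceil\log\rho\rceil+2$ steps.
A root path consists of at most $\log n+1$ such parts, with $k'=0$ for the last.
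Hence every vertex is active after
\[
    T/\rho+(\log n+1)(\log n+3)\leq L
\]
steps, and~\eqref{eq:lp3} holds.
\qed

\section{Multicast and Gossip}
\label{sec:variants}

In \emph{multicast}, only the vertices of a given set $R\subseteq V$ must be informed, and other vertices may help.
In \emph{gossip}, every vertex starts with its own rumor and must learn all the others.
The calls of a round then form a matching, and the two ends of a call exchange everything they know.

\begin{corollary}
For both problems, a schedule of length $O(b^*(\log\log n)^7)+\polylog n$ can be found w.h.p.\ in time $n^{O(\log^2 n)}$, where $b^*$ is the optimal length.
\end{corollary}

\begin{proof}
For multicast, impose~\eqref{eq:lp3} only for $v\in R$.
Feasibility is proved as before, using the tree of an optimal multicast schedule.
Initially mark only $(s,0)$ and the nodes $(v,L)$ with $v\in R$.
The rounding is unchanged, and Claim~\ref{clm:dist} holds for every vertex that is marked in some layer.

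For gossip, fix any vertex $s$.
Its rumor must reach everyone, so $b^*\geq b(G,s)$.
The schedule of Theorem~\ref{thm:main} calls every vertex other than $s$ exactly once, so the calls of each round form a matching.
Running it backwards collects all rumors at $s$, and running it forwards distributes them.
\end{proof}

\end{document}
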